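# The Muskat problem with viscosity jump for non-smooth interfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove existence, uniqueness and instantaneous smoothing for the two-dimensional Muskat problem with unequal viscosities under two scale-invariant hypotheses. The initial curve must be nearly flat at small scales, and its vortex-sheet strength must be dominated by its Rayleigh–Taylor function. The curve need not be a graph or have a continuous tangent. Its velocity may be unbounded, and its Rayleigh–Taylor function need not be bounded below. If the curve is nearly flat at all scales, the solution is global. This gives global smooth solutions starting from corners and from logarithmic spirals.

## 1. Introduction

Two fluids with viscosities $\mu^\pm>0$, $\mu^+\ne\mu^-$, and densities $\varrho^+<\varrho^-$ fill the regions $\Omega^\pm(t)$ above and below a curve $\Gamma(t)$. They obey Darcy's law
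$$\mu u=-\nabla p-\mathrm g\varrho\, e_2,\qquad \operatorname{div}u=0\quad\text{in }\mathbb R^2,$$
and the curve moves with the fluid. Let $n$ be the unit normal pointing into $\Omega^+$. The Rayleigh–Taylor function is $\sigma=(\nabla p^+-\nabla p^-)\cdot n$.

### Known results

Córdoba, Córdoba and Gancedo [1] proved local existence for periodic $H^3$ curves satisfying the arc-chord condition and $\sigma>0$. For graphs, the regularity was lowered to $H^2$ [2, 3] and to $H^s$, $s>3/2$ [4].

The best large-data result known to me is due to Abels, Matioc and Walker [5]. It gives local well-posedness for graphs in the critical space $B^{1+1/p}_{p,1}(\mathbb R)$, $1<p<\infty$, with $\sigma>0$. Global solutions are known for graphs that are small in the Wiener norm [6] or in $\dot B^1_{\infty,1}$ [7]. In all these results the tangent is continuous, the velocity is bounded and $\inf\sigma>0$. Bazaliy and Vasylyeva [8] treat certain interfaces with an isolated corner, locally in time.

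Rougher graphs can be handled when the viscosities are equal: $C^1$ data [9], $H^{3/2}$ data [10], slopes less than one [11], and small corners [12]. Lipschitz graphs can be handled in the one-phase problem [13]. Those proofs use an explicit contour equation or a comparison principle, and neither is available here.

### Reduction and definitions

Put $V=\mathrm g(\varrho^--\varrho^+)/(\mu^--\mu^+)$ and $v=u+Ve_2$, as in Saffman and Taylor [14]. The quantity $\mathrm g\varrho-\mu V$ is the same in both fluids. Hence $\mu v$ is a gradient, and $\sigma=(\mu^--\mu^+)\,v\cdot n$.

Pass to the frame in which the velocity is $v$, reflect vertically if $V<0$, and rescale time. The problem becomes
$$v=c\nabla q,\qquad \operatorname{div}v=0,\qquad v\to e_2\ \text{ as }|X_2|\to\infty, \tag{1.1}$$
where
$$c=1\text{ in }\Omega^+,\qquad c=k:=\frac{\min\mu^\pm}{\max\mu^\pm}\in(0,1)\text{ in }\Omega^-.$$
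The curve has normal speed $v\cdot n$, which is a positive multiple of $\sigma$. We write $v^+$ for the trace of $v$ from $\Omega^+$, and define the stream function $\psi$ by $v=(-\partial_2\psi,\partial_1\psi)$.

For a simple curve $\Gamma$ set
$$\kappa(r)=\sup\left\{\frac{|X-X'|+|X'-X''|}{|X-X''|}:\ X'\text{ lies between }X,X''\text{ on }\Gamma,\ \ 0<|X-X''|\le r\right\}.$$
This is at most the arc-chord ratio at scales up to $r$. An *interface* is a simple curve that lies in a strip $|X_2|\le H$, runs from $X_1=-\infty$ to $X_1=+\infty$, and has $\kappa(\infty)<\infty$. This covers both periodic and asymptotically flat curves. Every interface determines a unique field $v$ (Lemma 2).

An interface satisfies **RT($M$)** if
$$|q(X)-q(X')|\le M\,|\psi(X)-\psi(X')|\qquad\text{for all }X,X'\in\Gamma .$$
Along a regular curve, the derivative of $\psi$ is $v\cdot n$, and the derivative of $q$ is a constant multiple of the vortex-sheet strength $\varpi$. So RT($M$) means $|\varpi|\le \mathrm{const}\cdot M\sigma$. It holds for some $M$ whenever $\varpi$ is bounded and $\inf\sigma>0$.

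A *solution* on $(0,T)$ with datum $\Gamma_0$ is a family of interfaces $\Gamma(t)$ such that:

- on compact time intervals it has a uniformly bi-Lipschitz parametrization $z(\alpha,t)$ with $z_t,z_\alpha,z_{\alpha\alpha}$ bounded and continuous;
- its normal speed is $v\cdot n$;
- $\Gamma(t)\to\Gamma_0$ in Hausdorff distance as $t\to0$.

A subscript $0$ refers to $\Gamma_0$. Let $G$ be the positive harmonic function in $\Omega_0^+$ that vanishes on $\Gamma_0$ and has $G-X_2$ bounded.

### Results

**Theorem A.** *Let $k\in(0,1)$ and $K,M\ge1$. There are $\delta,\varepsilon>0$ with the following property. Let $\Gamma_0\subset\{|X_2|\le H\}$ be an interface satisfying RT($M$) and*
$$\kappa(\infty)\le K,\qquad \kappa(r_0)\le1+\delta\quad\text{for some }r_0\in(0,\infty].$$
*Then there is $T=T(k,K,M,r_0,H)>0$, with $T=\infty$ if $r_0=\infty$, such that the following hold.*

*(a) There is a solution on $(0,T)$, of class $C^\infty$ in space and time. It satisfies $\Gamma(t)\subset\Omega_0^+$ and, on $\Gamma(t)$,*
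$$\angle(n,\nabla G)\le\varepsilon,\qquad \frac{|v_0|}{2M}\le v\cdot n\le|v^+|\le2M|v_0|. \tag{U}$$

*(b) Every solution on $(0,T')$, $T'\le T$, that lies in $\Omega_0^+$ and satisfies (U) coincides with it.*

*(c) On the set of data satisfying the hypotheses with fixed constants, $\Gamma_0\mapsto\Gamma(t)$ is continuous for local Hausdorff convergence.*

*(d) If $\Gamma_0$ is periodic, so is $\Gamma(t)$. If also $r_0=\infty$, then $\Gamma(t)$ is a graph for large $t$, and its slope tends to zero uniformly.*

For $C^1$ curves there is no smallness condition, and the uniqueness class is the natural one.

**Corollary B.** *Let $\Gamma_0$ be an interface with a bi-Lipschitz parametrization whose derivative is uniformly continuous. Suppose that its velocity is bounded and uniformly continuous on each side, and that $\inf\sigma_0>0$. Then for some $T>0$ there is exactly one solution on $(0,T)$ such that:*

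- *positions and unit tangents converge uniformly to those of $\Gamma_0$ as $t\to0$, in some parametrization;*
- *for small $t$, $|v^+|$ is bounded above and $\sigma$ is bounded below by a positive constant.*

*This solution is $C^\infty$ for $t>0$.*

**Theorem C.** *For every $k\in(0,1)$, Theorem A applies with $r_0=\infty$ to periodic interfaces of each of the following kinds:*

1. *curves with a corner at which the velocity is unbounded;*
2. *curves with a double logarithmic spiral, at whose centre the velocity is unbounded;*
3. *curves with a double logarithmic spiral, at whose centre $\sigma_0$ tends to zero.*

*Consequently there are global smooth solutions with $\sigma>0$ whose smooth initial curve winds around a point any prescribed number of times.*

### What is new

If $\kappa(0+)=1$, Theorem A requires only RT($M$) for some $M$. This applies to every arc-chord curve whose unit tangent is uniformly continuous, or merely in VMO. Indeed, on any arc, $1-(\text{chord}/\text{length})^2$ equals the mean square oscillation of the tangent.

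For $\mu^+\neq\mu^-$, Theorem A therefore covers all data in [1] and [5], since there the tangent is uniformly continuous, $\varpi$ is bounded and $\inf\sigma>0$. It also covers periodic arc-chord curves of class $C^1$ or $H^{3/2}$ satisfying RT($M$), whether or not they are graphs. The lifespan involves no Sobolev, Besov or Hölder norm. Theorem C shows that the data may fail each of the three properties common to [1–7], even for global solutions.

We do not treat equal viscosities or the one-phase problem. The continuity in (c) is weaker than the norm continuity proved in [5, 7] on their smaller classes.

### Method

In the frame (1.1), the Rayleigh–Taylor condition says that the interface advances into the less viscous fluid. So $\Gamma(t)$ can be written as a graph in conformal coordinates of the *initial* domain $\Omega_0^+$. We measure it at a space-dependent scale, namely the distance it has travelled. At that scale the equation is a small perturbation of a linear parabolic equation.

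Several tools are borrowed:

- compactness iteration for elliptic equations [15];
- quasiconformality of $\psi+iq$ (compare [16]);
- the relation between $\kappa$ and the Riemann map [17, Ch. 11];
- scale-invariant fixed-point norms (compare [18]);
- Angenent's parameter trick [19];
- Schauder estimates by blow-up [20].

## 2. Elliptic preliminaries

Fix $\gamma=1/2$. Write $\langle F\rangle_R=(|B_R|^{-1}\int_{B_R}|F|^2)^{1/2}$.

Let $c^\lambda$ equal $1$ above the horizontal line of height $\lambda$ and $k$ below it. A *laminate* is any rotation of some $c^\lambda$. A coefficient is *$\beta$-flat* on a ball if its mean absolute difference from some laminate there is at most $\beta$. "Piecewise $C^\gamma$" means $C^\gamma$ up to the line on each side.

We use the following standard facts.

**(S)** Let $B$ be uniformly elliptic, let $B$ and $\Phi$ be piecewise $C^\gamma$, and let $\operatorname{div}(c^\lambda B\nabla D)=\operatorname{div}\Phi$. On compact subsets, the piecewise $C^\gamma$ norm of $\nabla D$ is controlled by that of $\Phi$ and by $\|D\|_{L^2}$ (see [21]). The same holds in $C^{j,\gamma}$, by tangential differentiation.

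In particular, solutions of the homogeneous equation for a laminate satisfy $\sup_{B_{R/2}}|\nabla U|\le C_0\langle\nabla U\rangle_R$. An entire solution with $\langle\nabla U\rangle_R\to0$ is therefore constant.

**(Q)** If $\kappa(\infty)\le K$, a conformal map of the upper half-plane onto $\Omega^+$ fixing $\infty$ extends to a $K'(K)$-quasiconformal map of the plane [22]. The $K'$-quasiconformal maps of the plane are uniformly quasisymmetric, with power-type control, and they form a compact family once normalized at two points. We also use Stoilow factorization and the measurable Riemann mapping theorem. See [23].

**Lemma 1.** *Let $0<a\le1$. There are $\beta,C>0$, depending on $a$ and $k$, with the following property. If $k\le c\le1$ is $\beta$-flat on $B_R$ for all $R\in[R_1,R_2]$, and $\operatorname{div}(c\nabla U)=\operatorname{div}F$ in $B_{R_2}$, then*
$$R_1^a\langle\nabla U\rangle_{R_1}\le C\Big(\frac{R_1}{R_2}\Big)^{a/2}R_2^a\langle\nabla U\rangle_{R_2}+C\sup_{R_1\le R\le R_2}R^a\langle F\rangle_R .$$

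*Proof.* Choose $\lambda<1/2$ with $2C_0\le\lambda^{-a/2}$. We claim that, for small $\beta$,
$$\langle\nabla U\rangle_{\lambda R}\le2C_0\langle\nabla U\rangle_R+C\langle F\rangle_R.$$
Otherwise there are counterexamples on $B_1$ with $\beta_j\to0$, $\langle\nabla U_j\rangle_1=1$ and $F_j\to0$ in $L^2$. Along a subsequence, $c_j$ converges a.e. to a laminate $c'$. After subtracting constants, $U_j$ converges weakly in $H^1$ to a solution $U$ for $c'$. Caccioppoli's inequality for
$$\operatorname{div}\big(c_j\nabla(U_j-U)\big)=\operatorname{div}\big(F_j+(c'-c_j)\nabla U\big)$$
gives strong convergence in $H^1(B_{1/2})$. Thus $\langle\nabla U\rangle_\lambda\ge2C_0$, contradicting (S).

So $\phi(R)=R^a\langle\nabla U\rangle_R$ satisfies $\phi(\lambda R)\le\lambda^{a/2}\phi(R)+CR^a\langle F\rangle_R$. Now iterate. ∎

**Lemma 2.** *Let $c$ be the coefficient of an interface in the strip $|X_2|\le H$, and let $F$ be bounded and supported in that strip. Then $\operatorname{div}(c\nabla U)=\operatorname{div}F$ has a solution with*
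$$\langle\nabla U\rangle_R\le C\|F\|_\infty(H/R)^{1/2}\qquad(R\ge H)$$
*on all balls centred on the horizontal axis. Up to constants, it is the only solution with $\langle\nabla U\rangle_R=O(R^{-a})$ for some $a>0$.*

*In particular, (1.1) has a unique solution with $\langle v-e_2\rangle_R=O(R^{-a})$ for some $a>0$. For this solution, $W=\psi+iq$ is a $k^{-1}$-quasiconformal homeomorphism of the plane, holomorphic in $\Omega^+$.*

This is our precise meaning of $v\to e_2$. The Birkhoff–Rott velocities in [1] and [5] satisfy it.

*Proof.* The coefficient is $CH/R$-flat on $B_R$. Solve in $B_{R_2}$ with zero boundary values. Apply the energy estimate and Lemma 1 with $a=1/2$, and let $R_2\to\infty$. Uniqueness follows from Lemma 1 with $F=0$, and it shows that the centre of the balls is irrelevant. For (1.1), take $U=q-X_2/c^0$ and $F=(1-c/c^0)e_2$.

The gradients of $\psi$ and $q$ are orthogonal, with $|\nabla\psi|=c|\nabla q|$ and $\det DW=c|\nabla q|^2$. So $W$ is $k^{-1}$-quasiregular, and it is holomorphic where $c=1$.

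As $R\to\infty$, $W(R\,\cdot)/R$ converges in $H^1_{loc}$ to the homeomorphism $X_1+iX_2/c^0$. By interior Hölder estimates the convergence is locally uniform. Hence $W$ has degree one at every value, on all sufficiently large balls. A nonconstant quasiregular map has positive local degree everywhere, so $W$ is bijective. ∎

**Lemma 3.** *Consider a sequence of interfaces, each transformed by an orientation-preserving similarity, whose coefficients converge a.e. to $c^0$. After adding constants and multiplying by positive constants, a subsequence of the potentials $q_j$ converges locally uniformly to $b_1X_1+b_2X_2/c^0$, with $(b_1,b_2)\ne0$.*

*Proof.* Normalize $W_j(0)=0$ and $|W_j(1)|=1$. A subsequence converges, locally uniformly and weakly in $H^1_{loc}$, to a quasiconformal map $W=\psi+iq$ with $\operatorname{div}(c^0\nabla q)=0$.

The map $W$ grows at most polynomially, and horizontal derivatives of $q$ solve the same equation. Repeated use of Caccioppoli's inequality gives $\partial_1^lq=0$ for large $l$. So $W$ is a holomorphic polynomial in the upper half-plane. It is injective there, so its degree is one or two.

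Degree two would give $|W(R)-W(-R)|=O(R)$ and $|W(R)-W(0)|\asymp R^2$, contradicting quasisymmetry. So $q$ is affine and nonconstant above the axis. The transmission conditions then determine it below. ∎

## 3. Conformal coordinates and the local scale

Let $\Gamma_0$ satisfy the hypotheses of Theorem A. From now on, $C$ depends only on $k,K,M$.

Let $Z$ map $\mathbb H=\{\zeta=x+iy:y>0\}$ conformally onto $\Omega_0^+$, fixing $\infty$, and extend it by (Q). The positive harmonic function $\operatorname{Im}Z+H$ has bounded boundary values. By the Herglotz representation we may dilate $\zeta$ so that $|\operatorname{Im}Z-y|\le H$. Then $G=\operatorname{Im}Z^{-1}$. Put
$$P=(W_0\circ Z)'=(\partial_y+i\partial_x)(q_0\circ Z).$$

Interior estimates for harmonic functions and Lemma 2 show that $Z'\to1$ and $P\to1$ uniformly as $y\to\infty$. Both $Z$ and $W_0\circ Z$ are univalent, so Koebe's distortion theorem gives
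$$\log Z'\text{ and }\log P\text{ are bounded on each half-plane }y\ge y_0>0. \tag{3.1}$$
Koebe's theorem and quasisymmetry give
$$|Z(\zeta)-Z(x)|\asymp r|Z'(x+ir)|\asymp\operatorname{dist}(Z(x+ir),\Gamma_0)\quad\text{if }x\in\mathbb R,\ |\zeta-x|=r. \tag{3.2}$$
By quasisymmetry and (3.1), these quantities tend to zero with $r$, uniformly in $x$. All these bounds depend only on $k,K,H$ and $y_0$.

**Lemma 4.** *In $\mathbb H$ we have $|\operatorname{Im}P|\le M\operatorname{Re}P$.*

*Proof.* Since $W_0$ is injective, RT($M$) makes $\psi_0\circ Z$ strictly monotone on $\mathbb R$. Let $\varsigma=\pm1$ be its direction, and set $u_\pm=\varsigma(M\psi_0\pm q_0)\circ Z$.

For $a>0$, the harmonic functions $u_\pm(\zeta+a)-u_\pm(\zeta)$ are nonnegative on $\mathbb R$. They are bounded, by (3.1) and the quasisymmetry of $W_0\circ Z$. So they are nonnegative in $\mathbb H$. Letting $a\to0$ gives $\varsigma(M\operatorname{Re}P\pm\operatorname{Im}P)\ge0$. Since $P\to1$ as $y\to\infty$, we have $\varsigma=1$. ∎

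Define the positive function $s=\operatorname{Re}P/|Z'|^2$. It is the vertical component of $v_0$ in the coordinate $\zeta$.

**Lemma 5.** *There are $\theta=\theta(\delta)$, tending to $0$ with $\delta$, and $y_*=y_*(k,K,M,\delta,r_0,H)\in(0,\infty]$, infinite if $r_0=\infty$, such that:*

*(i) $c_0$ is $\theta$-flat on every ball centred on $\Gamma_0$ of radius at most $\delta r_0$;*

*(ii) for $g\in\{Z',P,s\}$ and all $\zeta,\zeta_0\in\mathbb H$ with $\operatorname{Im}\zeta_0\le y_*$,*
$$|\log g(\zeta)-\log g(\zeta_0)|\le\theta\, d_{\mathbb H}(\zeta,\zeta_0),$$
*where $d_{\mathbb H}$ is the hyperbolic distance.*

*Proof.* Take any sequence of data with $\delta\to0$, and points $x_0+iy_0$ with $y_0|Z'(x_0+iy_0)|\le\delta r_0$. By (Q) and (3.2), the maps
$$\zeta\mapsto\frac{Z(x_0+y_0\zeta)-Z(x_0)}{y_0Z'(x_0+iy_0)} \tag{3.3}$$
subconverge to a quasiconformal map.

Any three ordered points on the limiting image of $\mathbb R$ give equality in the triangle inequality. So that image is a line. The limit is conformal on $\mathbb H$, fixes $0$ and $\infty$, and has derivative $1$ at $i$. It is therefore the identity on $\overline{\mathbb H}$.

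The rescaled coefficients thus converge a.e. to $c^0$. This proves (i), because $y|Z'(x_0+iy)|$ takes every positive value. By Lemma 3, $P(x_0+y_0\zeta)/P(x_0+iy_0)\to1$ locally uniformly in $\mathbb H$. Consequently
$$y|Z''/Z'|+y|P'/P|\le\theta/2\quad\text{whenever }y|Z'|\le\delta r_0.$$
This covers a strip $0<y\le y_1$, and all of $\mathbb H$ if $r_0=\infty$.

Integrate along the geodesic from $\zeta_0$ to $\zeta$. If it rises above $y_1$, the part above $y_1$ changes $\log g$ by a bounded amount, by (3.1). In that case $d_{\mathbb H}(\zeta,\zeta_0)\ge\log(y_1/y_*)$, so this amount is at most $\frac\theta2d_{\mathbb H}(\zeta,\zeta_0)$ when $y_*$ is small. This proves (ii) for $Z'$ and $P$.

Finally, $\log\operatorname{Re}P=\log|P|+\log\cos\arg P$. By Lemma 4, (ii) follows for $s$ after replacing $\theta$ by $(M+3)\theta$. ∎

Let $\tau(x,y)=y/s(x+iy)$. For small $\delta$ and $y\le y_*$,
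$$s\,\tau_y=y\,\partial_y\log\tau\in[\tfrac12,2]. \tag{3.4}$$
So $\tau$ increases in $y$, starting from $0$.

We shall decrease $y_*$ once more in Lemma 6. With its final value, (3.1) lets us choose $T>0$, depending only on the stated constants, such that $8M^2T\le\inf_x\tau(x,y_*)$. If $r_0=\infty$, take $T=\infty$. For $0<t<T$ define $\rho(x,t)<y_*$, $S$ and $m$ by
$$\tau(x,\rho)=t,\qquad S=\rho/t=s(x+i\rho),\qquad m=\frac{\operatorname{Im}P}{\operatorname{Re}P}(x+i\rho).$$
On compact time intervals these functions have bounded derivatives of all orders, and $\rho$ and $S$ are bounded above and below. Also $\rho\to0$ uniformly as $t\to0$.

For $f>0$, let $q_f$ and $c_f$ be the potential and coefficient of the interface $\Gamma_f=\{Z(x+if(x))\}$. Define the flux
$$E[f]=(\partial_y-f_x\partial_x)(q_f\circ Z)\big|_{y=f(x)+}.$$
The normal speed of $\Gamma_f$ is $|Z'|f_t/\sqrt{1+f_x^2}$, while $v\cdot n=E[f]/(|Z'|\sqrt{1+f_x^2})$. The Muskat problem is therefore
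$$f_t=\mathcal M[f]:=|Z'(x+if)|^{-2}E[f]. \tag{3.5}$$
At time $t$ we use the norms
$$|g|_j=\sup_{x_0}\big\|g\big(x_0+\rho(x_0,t)\,\cdot\big)\big\|_{C^{j,\gamma}[-1,1]},\qquad j=0,1.$$

**Normalized variables.** Given a base point $(x_0,t_0)$, put $y_0=\rho(x_0,t_0)$ and make the following changes:

- Replace $Z$ by (3.3), and apply the corresponding similarity to the physical plane.
- Divide all potentials by $y_0\operatorname{Re}P(x_0+iy_0)$.
- Divide $x-x_0$, $f$ and $\rho$ by $y_0$, and divide $t$ by $t_0$.

Equation (3.5) is unchanged. The base point becomes $(0,1)$, and $Z(0)=0$, $Z'(i)=\operatorname{Re}P(i)=1$.

**Convention.** Limits and $o(1)$ refer to an arbitrary sequence of data with $\delta\to0$, with arbitrary base points. We suppress the index and pass to subsequences freely. By contradiction, such statements are equivalent to uniform estimates for small $\delta$. In particular, a quantity that is $o(1)$ in $C^{j,\gamma}[-1,1]$ in normalized variables is $o(1)$ in $|\cdot|_j$, uniformly in $t$.

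In normalized variables, Lemma 5(ii) and (Q) give $Z\to\mathrm{id}$ locally uniformly on $\overline{\mathbb H}$ and smoothly in $\mathbb H$. They also give $P\to1+im_0$ smoothly in $\mathbb H$, with $|m_0|\le M$. By the implicit function theorem,
$$\rho\to t,\qquad S\to1,\qquad m\to m_0\qquad\text{in }C^\infty_{loc}(\mathbb R\times(0,1]). \tag{3.6}$$

## 4. The flux

In this section time is fixed and variables are normalized. Put $N=64M^4$, and let
$$\Sigma=Z(\{0<y<2N\rho(x)\}).$$
The first lemma controls the influence of distant parts of this layer.

**Lemma 6.** *For small $\delta$ and all $R\ge1$,*
$$\int_{\Sigma\cap B_R}(1+|\nabla q_0|^2)\le CR^{3/2}. \tag{4.1}$$
*Suppose also that $k\le c\le1$, that $c=c_0$ outside $\Sigma$, and that $\operatorname{div}(c\nabla U)=\operatorname{div}F$ with $|F|\le|\nabla q_0|\mathbf 1_\Sigma$. If $\langle\nabla U\rangle_R=O(R^{-1/4})$ as $R\to\infty$, then*
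$$\langle\nabla U\rangle_R\le CR^{-1/8}\qquad(R\ge1). \tag{4.2}$$

*Proof.* We have $e^{d_{\mathbb H}(\zeta,i)}\le(1+|\zeta|)^2/y$. By Lemma 5, each of $|Z'|$, $|P|$ and $s$ is at most $C(1+|\zeta|)^{2\theta}y^{-\theta}$. The identity $\rho=s(x+i\rho)$ then gives $\rho\le C(1+|x|)^{C\theta}$. By (3.2) and Lemma 5, $|Z(\zeta)|\ge|\zeta|^{1-\theta}/C$ for $|\zeta|\ge1$.

In the variable $\zeta$, the integrand of (4.1) is $|Z'|^2+|P|^2$. So the integral is at most
$$C\int_{|x|\le CR^{1+2\theta}}\int_0^{2N\rho(x)}(1+|\zeta|)^{4\theta}y^{-2\theta}\,dy\,dx\le CR^{1+C\theta}.$$
This proves (4.1), and it gives $\langle F\rangle_R\le CR^{-1/4}$.

Let $\ell$ be the physical length that was normalized to $1$. Put $R_1=\delta r_0/\ell$ and $R_2=\max(R_1,CH/\ell)$. By (4.1) and Lemma 5(i), there is a constant $L=L(k,K,M)$ such that $c$ is flat enough for Lemma 1, with $a=1/4$ or $a=1/8$, whenever $L\le R\le R_1$ or $R\ge\max(L,R_2)$.

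If $r_0=\infty$, apply Lemma 1 with $a=1/4$ and let the outer radius tend to infinity. This gives (4.2) for $R\geq L$.

If $r_0<\infty$, the ratio $R_2/R_1$ does not depend on $\ell$. Decrease $y_*$ so that $R_1\ge L$ and $R_2/R_1\le R_1^{1/8}$ at every base point. Lemma 1 gives $\langle\nabla U\rangle_R\le CR^{-1/4}$ for $R\ge R_2$. For $R_1\le R\le R_2$ it follows that
$$\langle\nabla U\rangle_R\le C(R_2/R_1)R_2^{-1/4}\le CR^{-1/8}.$$
Lemma 1 with $a=1/8$ extends this to $L\le R\le R_1$.

In both cases the range $1\le R\le L$ costs only a constant. ∎

Consider a chart $\Psi(x,\xi)=Z(x+iY(x,\xi))$ with $Y(x,1)=f(x)$ and $Y_\xi>0$. By conformal invariance, $Q=q_f\circ\Psi$ satisfies
$$\operatorname{div}(c^1B\nabla Q)=0,\qquad B=\begin{pmatrix}Y_\xi&-Y_x\\-Y_x&(1+Y_x^2)/Y_\xi\end{pmatrix},\qquad E[f]=e_2\cdot B\nabla Q\big|_{\xi=1+}. \tag{4.3}$$

**Lemma 7.** *Suppose that $N^{-1}\le f/\rho\le N$ and $|f_x|_0=o(1)$, so that $f$ tends to a constant $\lambda$ in $C^{1,\gamma}_{loc}$. In the chart $Y=\xi f$,*
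$$\nabla Q\to(m_0,\lambda/c^1)\quad\text{in piecewise }C^\gamma_{loc}(\{\xi>0\}).$$
*In particular $E[f]\to1$ in $C^\gamma_{loc}$, and $|v^+-v_0|=o(1)|v_0|$ on $\Gamma_f$.*

*Proof.* The function $U=q_f-q_0$ solves $\operatorname{div}(c_f\nabla U)=\operatorname{div}((c_0-c_f)\nabla q_0)$. By Lemmas 2 and 6 it satisfies (4.2).

The source is bounded in $L^2_{loc}$ by (4.1). It converges a.e., hence weakly, to $(1-k)(m_0,1)\mathbf 1_{\{0<y<\lambda\}}$. Also $c_f\to c^\lambda$ a.e.

The limit equation has a solution with gradient $(0,k^{-1}-1)\mathbf 1_{\{0<y<\lambda\}}$. By (4.2) and the Liouville property in (S), this is the weak limit of $\nabla U$.

Hence, modulo constants, $Q\to Q_\infty=m_0x+\lambda(\xi-1)/c^1$ in $L^2_{loc}(\{\xi>0\})$. Since $B\to\operatorname{diag}(\lambda,1/\lambda)$ in $C^\gamma_{loc}$, applying (S) to $Q-Q_\infty$ finishes the proof. ∎

### The flat linearized problem

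Let $\Lambda=|\partial_x|$, and define
$$A=\frac{1-k}{1+k}>0,\qquad \mathcal L_mh=A\Lambda h+(1-A)m\,h_x .$$
Fix $\chi\in C_c^\infty((\frac12,\frac32))$ with $\chi=1$ on $[\frac34,\frac54]$. For a constant $m$ and a compactly supported $h\in C^{1,\gamma}$, put
$$Q^\flat=mx+\frac{\xi-1}{c^1},\qquad B'[h]=\begin{pmatrix}h\chi'&-h_x\chi\\-h_x\chi&-h\chi'\end{pmatrix},\qquad \Phi^\flat[h]=c^1B'[h]\nabla Q^\flat .$$
Here $B'[h]$ is the derivative of $B$ at $Y=\xi$ in the direction $h(x)\chi(\xi)$.

Let $u^\pm$ be the Poisson extensions to $\pm(\xi-1)>0$ of the boundary values
$$u^+=A(h-m\Lambda^{-1}h_x),\qquad u^-=u^++(1-k^{-1})h.$$
Then $U^\flat[h]=u^\pm+h\chi/c^1$ is continuous across $\xi=1$, and
$$c^1\nabla U^\flat+\Phi^\flat=c^1\big(\nabla u^\pm+m(h\chi',-h_x\chi)\big).$$
This field is divergence free on each side. Its normal traces are $-\Lambda u^+-mh_x$ and $k(\Lambda u^--mh_x)$, and both equal $-\mathcal L_mh$. Thus
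$$\operatorname{div}(c^1\nabla U^\flat+\Phi^\flat)=0,\qquad e_2\cdot(c^1\nabla U^\flat+\Phi^\flat)\big|_{\xi=1}=-\mathcal L_mh. \tag{4.4}$$

The components of $\nabla u^\pm$ are linear combinations of first derivatives of the Poisson extension of $h$. So $\nabla U^\flat$ is bounded in piecewise $C^\gamma$ by $C\|h\|_{C^{1,\gamma}}$, and
$$|\nabla U^\flat|\le C\|h\|_{C^{1,\gamma}}(1+|\xi|)^{-1}. \tag{4.5}$$

**Lemma 8.** *Let $f_i=\rho(1+w_i)$ with $|w_i|_1=o(1)$, $i=1,2$. Suppose $d=|w_1-w_2|_1>0$, and put $h=(w_1-w_2)/d$. Then*
$$\frac{E[f_1]-E[f_2]}{d}=-\mathcal L_{m_0}h+o(1)\quad\text{in }C^\gamma_{loc}.$$

*Proof.* Use the charts $\Psi_1,\Psi_2$ given by $Y_2=\xi f_2$ and $Y_1=Y_2+(f_1-f_2)\chi$. They agree outside the band $\frac12<\xi<\frac32$. By (4.3), $\widetilde U=(Q_1-Q_2)/d$ solves
$$\operatorname{div}(c^1B_1\nabla\widetilde U+\Phi)=0,\qquad \Phi=c^1\,\frac{B_1-B_2}{d}\,\nabla Q_2 .$$
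By (3.6) and Lemma 7, we have $B_1=I+o(1)$ and $\Phi=\Phi^\flat[h]+o(1)$ in piecewise $C^\gamma_{loc}$, where $\Phi^\flat$ is formed with $m=m_0$.

Extend $\Psi_2\circ\Psi_1^{-1}$ to the plane by the identity, and set
$$U=\big(q_{f_1}-q_{f_2}\circ\Psi_2\circ\Psi_1^{-1}\big)/d.$$
Then $U\circ\Psi_1=\widetilde U$. In the whole plane, $\operatorname{div}(c_{f_1}\nabla U+F)=0$, where $F\circ\Psi_1=D\Psi_1\Phi/\det D\Psi_1$ on the band and $F=0$ elsewhere.

On the image of the segment $x=0$ of the band we have $|F|\le C|\nabla q_0|$. This inequality is invariant under normalization, and the base point is arbitrary. Therefore $|F|\le C|\nabla q_0|\mathbf 1_\Sigma$ everywhere.

In the same way, Lemma 7 gives $|\nabla U|\le C|\nabla q_0|/d$ on the image of the band. Elsewhere $U=(q_{f_1}-q_{f_2})/d$. So $\langle\nabla U\rangle_R=O(R^{-1/4})$ by (4.1) and Lemma 2. Lemma 6 now gives (4.2), with a constant independent of $d$.

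We have $\|h\|_\infty\le1$. By (3.6), $h$ is bounded in $C^{1,\gamma}$ on intervals $[-2L,2L]$ with $L\to\infty$ slowly. Let $\tilde h$ be $h$ multiplied by a smooth cutoff that equals $1$ on $[-L,L]$ and is supported in $[-2L,2L]$. Then $\tilde h$ is bounded in $C^{1,\gamma}(\mathbb R)$, and $\Lambda(h-\tilde h)\to0$ in $C^\gamma_{loc}$.

Pass to a subsequence with $h\to h_\infty$ in $C^1_{loc}$. Modulo constants, the weak limits of $U$ and $U^\flat[\tilde h]$ both solve
$$\operatorname{div}(c^1\nabla U_\infty+\Phi^\flat[h_\infty])=0\quad\text{in }\mathbb R^2.$$
By (4.2), (4.5) and the Liouville property, they differ by a constant.

So $D=\widetilde U-U^\flat[\tilde h]$ tends to zero in $L^2_{loc}(\{\xi>0\})$, modulo constants. It satisfies
$$\operatorname{div}(c^1B_1\nabla D)=-\operatorname{div}\big(\Phi-\Phi^\flat[\tilde h]+c^1(B_1-I)\nabla U^\flat[\tilde h]\big).$$
The field on the right is $o(1)$ in piecewise $C^\gamma_{loc}$. By (S), so is $\nabla D$. Finally,
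$$\frac{E[f_1]-E[f_2]}{d}=e_2\cdot(B_1\nabla\widetilde U+\Phi)\big|_{\xi=1+},$$
and (4.4) gives the result. ∎

## 5. The linear evolution

**Lemma 9.** *Let $b(t)\in[C_1^{-1},C_1]$ and $\bar m(t)\in[-C_1,C_1]$ be measurable. Let $u$ be bounded on $\mathbb R\times[\frac12,1]$, with $u(t)$ bounded in $C^{1,\gamma}[-4,4]$. If $u_t+b\mathcal L_{\bar m}u=g$ for $|x|\le3$, then*
$$\|u(1)\|_{C^{1,\gamma}[-1,1]}\le C(k,C_1)\sup_t\big(\|g\|_{C^\gamma[-3,3]}+\|u\|_{C^1[-4,4]}+\|u\|_{L^\infty(\mathbb R)}\big).$$

*Proof.* Take a smooth $\varphi(x,t)$, supported in $|x|\le2$, $t>\frac12$, and equal to $1$ on $[-1,1]\times\{1\}$. Then $\varphi u$ solves the equation on $\mathbb R$, with zero initial value and source
$$\varphi g+\varphi_tu+b[\mathcal L_{\bar m},\varphi]u.$$

We claim that the $C^\gamma(\mathbb R)$ norm of this source is bounded by the right-hand side of the estimate. Only $[\Lambda,\varphi]u$ needs comment. Split $u=u_1+u_2$, with $u_1$ supported in $[-4,4]$ and $u_2=0$ on $[-3,3]$. With $\mathcal H$ the Hilbert transform,
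$$[\Lambda,\varphi]u=\mathcal H(\varphi_xu_1)+[\mathcal H,\varphi]\partial_xu_1-\varphi\Lambda u_2.$$
The first term is controlled in $C^\gamma$ by $\|u_1\|_{C^1}$. The other two have smooth kernels.

The propagator from $t'$ to $t$ is a translation composed with $\exp(-A\Lambda\int_{t'}^tb)$. It is a contraction on $L^\infty$. On the Littlewood–Paley block of frequency $2^j$, its $L^\infty$ norm is at most $Ce^{-2^j(t-t')/C}$. Duhamel's formula therefore gains one derivative in the Hölder scale. ∎

For $j=0,1$, let $\mathcal X_j$ be the Banach space of continuous functions on $\mathbb R\times(0,T)$ with
$$\|g\|_j=\sup_{0<t<T}t^{-j}|g(t)|_j<\infty.$$
Everything below also holds with any $T'\le T$ in place of $T$.

**Lemma 10.** *For small $\delta$ and $g\in\mathcal X_0$, the equation $\eta_t+S\mathcal L_m\eta=g$ has a unique solution $\eta=\mathcal Rg\in\mathcal X_1$. It satisfies $\|\eta\|_1\le C\|g\|_0$.*

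*Proof.* We have $\Lambda\eta\ge0$ at a global maximum of $\eta$, so the maximum principle holds for bounded solutions on compact time intervals. (To localize the maximum, subtract a small multiple of $(1+x^2)^{1/4}+C't$.) Letting the initial time tend to zero gives
$$\|\eta(t)\|_\infty\le t\|g\|_0.$$
In particular, the solution is unique.

Normalize at any base point, dividing $\eta$ by $t_0$. By (3.6),
$$\eta_t+\mathcal L_{m_0}\eta=g+o(1)\|\eta\|_1\quad\text{in }C^\gamma[-3,3],\qquad \tfrac12\le t\le1.$$
Apply Lemma 9, and interpolate the $C^1$ norm between $L^\infty$ and $C^{1,\gamma}$. Taking the supremum over base points gives $\|\eta\|_1\le C\|g\|_0+\frac12\|\eta\|_1$.

For existence, suppose first that $g=0$ for $t\le t_1$. On a compact interval $[t_1,t_2]$ the coefficients have bounded derivatives and $S$ is bounded below. Lemma 9 at a small fixed scale, together with the maximum principle, gives the a priori estimate from $L^\infty_tC^\gamma_x$ to $L^\infty_tC^{1,\gamma}_x$. The method of continuity, starting from $\partial_t+A\Lambda$, then gives a solution that vanishes for $t\le t_1$.

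For general $g$, cut off near $t=0$ and pass to the limit, using the uniform estimate and the Arzelà–Ascoli theorem. ∎

## 6. Existence and regularity

### The fixed point

Write $f=S(t+\eta)=\rho(1+w)$, where $w=\eta/t$. Then (3.5) is equivalent to
$$\eta_t+S\mathcal L_m\eta=\mathcal N(\eta):=\frac{\mathcal M[f]}S-1-\frac{tS_t}S(1+w)+S\mathcal L_m\eta .$$
The expression $\mathcal N$ is invariant under normalization.

It is also continuous in $(x,t)$. Indeed, let $f_j\to f$ locally uniformly, with uniform $C^{1,\gamma}$ bounds and a uniform positive lower bound. The estimate and the uniqueness in Lemma 2 give weak convergence of the potentials. Then (S) gives locally uniform convergence of the fluxes.

Lemma 7 and (3.6) give $\|\mathcal N(0)\|_0=o(1)$. In normalized variables $|Z'|^{-2}\to1$ smoothly in $\mathbb H$. So Lemmas 7 and 8 give
$$\mathcal M[f_1]-\mathcal M[f_2]=-\mathcal L_{m_0}(w_1-w_2)+o(1)|w_1-w_2|_1\quad\text{in }C^\gamma_{loc}.$$
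By (3.6), the leading term cancels against $S\mathcal L_m(\eta_1-\eta_2)$. Therefore
$$\|\mathcal N(\eta_1)-\mathcal N(\eta_2)\|_0=o(1)\|\eta_1-\eta_2\|_1\qquad\text{as }\delta,\|\eta_1\|_1,\|\eta_2\|_1\to0.$$

By Lemma 10 there is $\varepsilon_0=\varepsilon_0(k,K,M)>0$ such that, for all small $\delta$, the map $\mathcal R\mathcal N$ is a $\frac12$-contraction of
$$\mathcal B=\{\eta\in\mathcal X_1:\|\eta\|_1\le\varepsilon_0\}$$
into itself. Hence **(3.5) has exactly one solution with $\eta\in\mathcal B$, and it satisfies $\|\eta\|_1=o(1)$.**

Since $f\le2\rho\to0$ uniformly as $t\to0$, (3.2) shows that $Z(x+if(x,t))\to Z(x)$ uniformly.

The angle between $n$ and $\nabla G$ is $\arctan|f_x|=o(1)$. By Lemma 4, $v_0\cdot\nabla G/|\nabla G|\ge|v_0|/(\sqrt2M)$. By Lemma 7, $|v^+-v_0|=o(1)|v_0|$. So for any prescribed $\varepsilon>0$, (U) holds once $\delta$ is small.

### Smoothness

Fix $0<t_1<t_2<T$. Bounds in this subsection may depend on the solution and on $t_1,t_2$.

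For $t\in[t_1,t_2]$, let $\Psi,B,Q$ belong to the chart $Y=\xi f$. Given a piecewise $C^\gamma$ field $\Phi$ supported in the band $\frac12\le\xi\le\frac32$, push it forward to $F$ as in Lemma 8. Solve $\operatorname{div}(c_f\nabla U+F)=0$ by Lemma 2, and let $\mathcal K\Phi$ be the restriction of $\nabla(U\circ\Psi)$ to the band. By Lemma 2 and (S), $\mathcal K$ is bounded in piecewise $C^\gamma$.

For small $\lambda$, and $g$ near $f$ in $C^{1,\gamma}(\mathbb R)$, consider the chart
$$(x,\xi)\mapsto Z\big(x+\lambda\chi+i(\xi f+(g-f)\chi)\big).$$
It agrees with $\Psi$ outside the band and sends $\xi=1$ onto $\Gamma_{g(\cdot-\lambda)}$. Its coefficient matrix $\widetilde B$ depends smoothly on $(\lambda,g)$. The pulled-back potential satisfies
$$\nabla\widetilde Q=\nabla Q+\mathcal K\big(c^1(\widetilde B-B)\nabla\widetilde Q\big).$$
By the Neumann series, the map
$$\mathcal M(\lambda,g):=\mathcal M[g(\cdot-\lambda)](\cdot+\lambda)$$
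is smooth from $\mathbb R\times C^{1,\gamma}$ to $C^\gamma$ near $(0,f)$, uniformly in $t\in[t_1,t_2]$.

Choose a smooth $\varphi(t)$ that vanishes for $t\le t_1$ and equals $1$ for $t\ge2t_1$. Consider
$$g_t=\mathcal M(\lambda\varphi,g)+\lambda\varphi'g_x\quad\text{on }(0,t_2),\qquad g=f\text{ for }t\le t_1 .$$
Write this in the fixed-point form above. Its linearization at $(0,f)$ is $I-\mathcal R\,D\mathcal N(\eta)$, acting on elements of $\mathcal X_1$ that vanish for $t\le t_1$. This operator is invertible by the contraction estimate. The implicit function theorem gives solutions $g_\lambda$ depending smoothly on $\lambda$.

The function $g_\lambda(x-\lambda\varphi(t),t)$ solves (3.5). Its associated $\eta$ has norm at most $C\|\eta\|_1+O(|\lambda|)$, where $C$ is an absolute constant coming from translating the intervals in $|\cdot|_1$. For small $\delta$ and $\lambda$ it lies in $\mathcal B$. By uniqueness,
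$$g_\lambda(x,t)=f(x+\lambda,t)\qquad\text{for }2t_1\le t<t_2.$$
So all $x$-derivatives of $f$ are bounded on compact time intervals.

With the higher-order form of (S), the same Neumann series shows that $\mathcal M$ is smooth from $C^{j+1,\gamma}$ to $C^{j,\gamma}$ near $f$, for every $j$. Then (3.5) gives smoothness in time. This proves Theorem A(a).

### Parts (c) and (d)

For (c), let $\Gamma_0^j\to\Gamma_0$, and normalize $\operatorname{Re}Z_j(i)=\operatorname{Re}Z(i)=0$. By (Q), $Z_j\to Z$ on $\overline{\mathbb H}$. By Lemma 2, $P_j\to P$. Hence $\rho_j\to\rho$ locally smoothly. The functions $\eta_j$ subconverge locally uniformly to an element of $\mathcal B$. The fluxes converge, by the argument used for the continuity of $\mathcal N$. So the limit solves (3.5) and is the fixed point for $\Gamma_0$.

For (d), note that $Z'$ and $P$ are periodic when $\Gamma_0$ is. By uniqueness, so is $f$. If $r_0=\infty$, then $\rho\to\infty$ uniformly as $t\to\infty$. The bound $|f_x|_0\le C$ shows that the Hölder seminorm of $f_x$ on a period tends to zero. Since $f_x$ has mean zero, $f_x\to0$ uniformly. Finally, $Z'\to1$ as $y\to\infty$.

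## 7. Uniqueness

Consider any solution in $\Omega_0^+$ satisfying (U). We show that its $\eta$ satisfies $\|\eta\|_1=o(1)$ as $\delta,\varepsilon\to0$.

**Step 1: the height is comparable to $\rho$.** The angle condition implies that $Z^{-1}(\Gamma(t))$ is a graph $y=f(x,t)$ with $|f_x|\le\tan\varepsilon\le1$. By (3.1) and (3.2), $f\to0$ as $t\to0$.

Since $|v_0|=|P|/|Z'|$ and $\operatorname{Re}P\le|P|\le\sqrt2M\operatorname{Re}P$, condition (U) gives
$$\frac1{2M}\le\frac{f_t}{s(x+if)}\le4M^2. \tag{7.1}$$
By (3.4), $(8M^2)^{-1}\le\partial_t[\tau(x,f)]\le8M^2$ as long as $f\le y_*$. The choice of $T$ keeps $f$ below $y_*$. Integrating and using (3.4) again gives $N^{-1}\le f/\rho\le N$.

**Step 2: $|f_x|_0=o(1)$.** Normalize at any base point. On $[-2,2]\times[\frac12,1]$ put $d(x,t)=\min(2-|x|,\,t-\frac12)$, and let
$$J=\max_{x,x',t}\ \min\big(d(x,t),d(x',t)\big)^\gamma\,\frac{|f_x(x,t)-f_x(x',t)|}{|x-x'|^\gamma}.$$
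The maximum is attained because $f$ is $C^2$ in $x$. It suffices to show that $J\to0$.

Suppose instead that $J\ge J_0>0$. Let the maximum be attained at $(x_*,x_*',t_*)$, where $d_*=d(x_*,t_*)\le d(x'_*,t_*)$. Put
$$\ell=\frac{d_*}{20}\,(J_0/J)^{1/\gamma}.$$
Divide $x$, $t$ and $f$ by $\ell$, and translate $(x_*,t_*)$ to $(0,1)$. In the new variables,
$$[f_x(t)]_{C^\gamma[-10,10]}\le10^{-\gamma}J_0\qquad(\tfrac12\le t\le1).$$
The Hölder quotient of $f_x(\cdot,1)$ between $0$ and the image of $x_*'$ equals $20^{-\gamma}J_0$. That image tends to $0$, because $\|f_x\|_\infty\to0$.

Let $u=\varphi(x)(f(x,t)-f(0,t))$, where $\varphi=1$ on $[-5,5]$ and $\varphi$ is supported in $[-6,6]$. Then $u$ is bounded in $C^{1,\gamma}$ and tends to zero in $C^1$. By interpolation, $\Lambda u\to0$ uniformly.

Put $b(t)=f_t(0,t)$. By (7.1) and Step 1, $b$ is bounded above and below by positive constants. Let $\bar m(t)$ be the ratio of the tangential to the normal component of $v^+$ at $x=0$. By (U), $|\bar m|\le2M$. We claim that
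$$u_t+b\,\mathcal L_{\bar m}u=o(1)\quad\text{in }C^\gamma[-3,3],\text{ uniformly in }t\in[\tfrac12,1]. \tag{7.2}$$

To prove this, take any sequence of times. The physical interfaces, centred at the point with $x=0$ and rescaled by $\ell$, converge to a horizontal line. Their coefficients converge to the corresponding laminate.

Use the chart $Y=\xi-1+f$ on $|x|<10$, $|\xi-1|<1/(8N)$. By Lemma 3, after normalizing by a positive factor and an additive constant,
$$Q\to b_1x+b_2(\xi-1)/c^1\quad\text{uniformly},\qquad (b_1,b_2)\neq0.$$
By (S), $\nabla Q$ is locally bounded in piecewise $C^\gamma$, so it converges locally uniformly on each side. Condition (U) gives $|b_1|\le2Mb_2$. We may therefore take $b_2=1$. The limit is then $Q^\flat$ with $m=b_1=\lim\bar m$.

For $|x|<5$, (4.3) and (4.4) show that $D=Q-Q^\flat-U^\flat[u]$ solves
$$\operatorname{div}(c^1\nabla D)=-\operatorname{div}\Big(c^1\operatorname{diag}(0,u_x^2)\nabla Q+c^1B'[u](\nabla Q-\nabla Q^\flat)\Big).$$
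Each term on the right contains two factors that are bounded in piecewise $C^\gamma$ and tend to zero uniformly. Such a product tends to zero in piecewise $C^\gamma$. Also $D\to0$ uniformly, modulo constants. By (S), $\nabla D\to0$ locally in piecewise $C^\gamma$.

By (4.4), the flux is therefore a positive multiple of $1-\mathcal L_{\bar m}u+o(1)$ in $C^\gamma[-3,3]$. The factor $|Z'|^{-2}$ tends to a constant in $C^\gamma$, and $\mathcal L_{\bar m}u\to0$ uniformly. Hence $f_t/b=1-\mathcal L_{\bar m}u+o(1)$, which is (7.2).

Lemma 9 now gives $\|u(1)\|_{C^{1,\gamma}[-1,1]}\to0$. This contradicts the value $20^{-\gamma}J_0$ of the Hölder quotient.

**Step 3: conclusion.** By Steps 1 and 2, Lemma 7 applies and gives $f_t=(1+o(1))S$ uniformly. By (3.6), also $\rho_t=(1+o(1))S$. Integrating from $t=0$ gives $f/\rho=1+o(1)$. Together with Step 2 this yields
$$\|\eta\|_1=\sup_t|f/\rho-1|_1=o(1).$$

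So there is $\varepsilon>0$ such that, for all small $\delta$, every solution satisfying (U) has $\eta\in\mathcal B$. It is then the solution of Section 6. Fix this $\varepsilon$, and decrease $\delta$ so that the constructed solution satisfies (U). Theorem A is proved. ∎

## 8. Proofs of Corollary B and Theorem C

**Proof of Corollary B.** The curve has $\kappa(\infty)<\infty$ and $\kappa(0+)=1$, and it satisfies RT($M$) for some $M$. Theorem A gives a smooth solution on some interval $(0,T)$.

By shrinking $r_0$ and the time interval we may take $\delta$ as small as we like. This changes neither $\rho$ nor the fixed point. Hence $f_x\to0$ and $|v^+-v_0|\to0$ uniformly on $\Gamma(t)$ as $t\to0$.

The convergence of (3.3) to the identity gives
$$\frac{Z(x+y)-Z(x)}{yZ'(x+iy)}\to1\quad\text{uniformly as }y\to0.$$
So the direction of $Z'(x+iy)$ converges uniformly to the tangent of $\Gamma_0$ at $Z(x)$. The solution therefore has the two stated properties.

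Now take any solution with those properties. For small times its normal speed is positive, so it lies in $\Omega_0^+$. The previous paragraph shows that $\angle(n,\nabla G)\to0$ uniformly as $t\to0$. Near $\Gamma_0$, $|v_0|$ is bounded above and below. So there is $M'\ge M$ such that, for every $\varepsilon>0$, both solutions satisfy (U) with $M'$ for small times. By Theorem A(b), applied with $M'$, they agree for small times.

Suppose they agree up to a time $t_1<T$. Our solution lies in the interior of $\mathcal B$. The other solution is Lipschitz in time and bounded in $C^2$ near $t_1$, hence continuous in $C^{1,\gamma}$. So it remains in $\mathcal B$ slightly beyond $t_1$, and the two agree there too. Thus they agree on $(0,T)$. ∎

**Proof of Theorem C.** We prescribe the image of the interface in the $(\psi,q)$-plane. Let $g$ be $2\pi$-periodic and Lipschitz, with $\|g'\|_\infty$ small. With $c=c^0(y)$, put
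$$\Xi(\zeta)=x+i\big(g(x)+y/c\big),\qquad \omega(\zeta)=\zeta+icg(x).$$
The map $\Xi$ is bi-Lipschitz. In each half-plane, $\omega$ has Beltrami coefficient $icg'/(2+icg')$. The measurable Riemann mapping theorem on $\mathbb C/2\pi\mathbb Z\cong\mathbb C\setminus\{0\}$ gives a quasiconformal map $\Theta$ with this coefficient and with $\Theta(\zeta+2\pi)=\Theta(\zeta)+2\pi$.

Set $\Gamma_0=\Theta(\mathbb R)$ and $\psi+iq=\Xi\circ\Theta^{-1}$. On each side of $\Gamma_0$, the map $\psi+icq=\omega\circ\Theta^{-1}$ is conformal. This says that $c\nabla q=(-\partial_2\psi,\partial_1\psi)$. The same map extends conformally across the corresponding end of the cylinder, so its derivative tends to $1$ exponentially. Hence $q$ is the potential of $\Gamma_0$.

On $\Gamma_0$ we have $q=g(\psi)$, so RT($1$) holds. As $\|g'\|_\infty\to0$ the dilatation of $\Theta$ tends to $1$, and compactness gives $\kappa(\infty)\to1$. So Theorem A applies, with $K=2$, $M=1$ and $r_0=\infty$, to every $g$ with small enough Lipschitz constant.

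Now choose $g(x)=m_\pm x$ for small $\pm x\ge0$. Define
$$R(m)=\log\frac{1+im}{1+ikm},\qquad \nu=\frac{2\pi i}{2\pi i+R(m_-)-R(m_+)}.$$
Near $0$, set
$$\phi=\log\omega\quad(0\le\arg\zeta\le\pi),\qquad \phi=\log\omega+R(m_-)\quad(\pi\le\arg\zeta\le2\pi),$$
using the branches for which $\operatorname{Im}\log\omega$ is close to $\arg\zeta$. Then $\phi$ is continuous across the negative axis, and it increases by $2\pi i/\nu$ in one turn.

So $e^{\nu\phi}$ is single valued, solves the same Beltrami equation as $\Theta$, and has winding number one about $0$. By Stoilow factorization, $\Theta-\Theta(0)$ is a conformal function of $e^{\nu\phi}$ near $0$. Consequently, with constants $a_\pm\ne0$,
$$\Theta(x)-\Theta(0)\sim a_\pm|x|^\nu\quad(x\to0^\pm),\qquad |v_0(\Theta(\zeta))|\asymp|\zeta|^{1-\operatorname{Re}\nu}.$$

*Corners.* Take $m_\pm=\pm m$ with $m>0$ small. Then $\nu=1+(1-k)m/\pi+O(m^2)$ is real and exceeds $1$, so the velocity is unbounded. The domain $\Omega_0^+$ has a corner of angle
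$$\nu(\pi-2\arctan m)=\pi-(1+k)m+O(m^2).$$

*Spirals.* Take $m_-=0$ and $m_+=m\ne0$ small. Then
$$\operatorname{Re}R(m)=\tfrac12\log\frac{1+m^2}{1+k^2m^2}>0,$$
so $\operatorname{Im}\nu\ne0$ and both branches are asymptotic to logarithmic spirals. Moreover $\operatorname{Re}\nu=1+(1-k)m/(2\pi)+O(m^2)$. For $m>0$ the velocity is unbounded at the centre. For $m<0$, both $v_0$ and $\sigma_0$ tend to zero there.

Finally, choose a compact subarc of a spiral that winds around the centre more than the prescribed number of times. The parametrizations $Z(x+if(x,t))$ converge uniformly to $Z(x)$. So for small $t_0>0$, the smooth curve $\Gamma(t_0)$ contains an arc that winds at least the prescribed number of times. Then $\Gamma(t_0+t)$, $t\ge0$, is the required global solution. ∎
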